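# Finite multiplicity for p-adic spherical pairs and generalized Gelfand–Graev models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a reductive group over a finite extension of $\mathbb Q_p$, and let $H$ be an algebraic subgroup. We prove the finite multiplicity conjecture: if $H$ has finitely many orbits on the flag variety of $G$, then $\operatorname{Hom}_H(\pi,\sigma)$ is finite-dimensional for every irreducible $\pi$ and every finite-dimensional $\sigma$. The converse also holds. More generally, finiteness of a model twisted by an additive character can be tested on its Iwahori-fixed vectors. Both results rest on a criterion valid for arbitrary $H$: the multiplicity of $\pi$ is finite whenever its wave front set meets the affine space defined by the model in an isotropic set.

## 1. Introduction

Let $F/\mathbb Q_p$ be a finite extension, with no restriction on $p$. Let $\mathbf G$ be a connected reductive $F$-group and $\mathbf P_0$ a minimal $F$-parabolic subgroup. Plain letters denote groups of $F$-points. Representations are smooth and complex.

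Brubaker, Bump and Friedberg [BBF] and Grodzicki [Gr] study models $\operatorname{Ind}_H^G\sigma$ through the Iwahori–Hecke algebra. They single out Kawanaka's generalized Gelfand–Graev models because these are expected to have small multiplicities. Grodzicki's results on $\mathrm{GSp}_{2n}$ for $n>2$ assume a uniqueness conjecture of this kind. Two basic questions lie behind this programme. Which models have finite multiplicities? Can this be decided from the Iwahori-fixed vectors alone?

### Previous results

The pair $(\mathbf G,\mathbf H)$ is called *$F$-spherical* if $H\backslash G/P_0$ is finite. Every spherical pair is $F$-spherical. It has been conjectured that $F$-spherical pairs have finite multiplicities; see [AAG, §2.3] and [YD, §3.2.2]. To my knowledge, the best general results are the following.

- Delorme [De, Theorem 4.5] proved the conjecture for a class of pairs that includes symmetric pairs.
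- Sakellaridis and Venkatesh [SV, Theorem 5.1.5] proved it for split $\mathbf G$ and spherical varieties satisfying their wavefront condition. This condition fails, for example, for $\mathrm{GL}_n\backslash \mathrm{SO}_{2n+1}$.
- Aizenbud, Avni and Gourevitch [AAG, Theorem A] showed that the conjecture implies finite generation of the Hecke modules $C_c^\infty(H\backslash G)^K$.
- Mœglin and Waldspurger [MW], and Varma [Va] for $p=2$, proved that generalized Whittaker models attached to maximal orbits of the wave front set have finite multiplicity. Deng [Den] recently proved nonvanishing for all orbits in the wave front set.

The real analogue of the conjecture is a theorem of Kobayashi and Oshima [KO]. Aizenbud and Gourevitch [AG] extended it to non-spherical pairs and small representations. They asked for a version twisted by additive characters, and for non-Archimedean analogues.

### New results

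**Theorem A.** *Let $\mathbf H\subset\mathbf G$ be any $F$-subgroup. Then $H\backslash G/P_0$ is finite if and only if*
$$\dim\operatorname{Hom}_H(\pi,\sigma)<\infty$$
*for every irreducible representation $\pi$ of $G$ and every finite-dimensional representation $\sigma$ of $H$.*

Fix a uniformizer $\varpi$ and a character $\psi$ of $F$ that is trivial on the ring of integers $\mathfrak o$ but not on $\varpi^{-1}\mathfrak o$. A **datum** $D=(\mathbf H,\lambda,\tau)$ consists of:

- an $F$-subgroup $\mathbf H\subset \mathbf G$;
- an $F$-homomorphism $\lambda:\mathbf H\to\mathbf G_a$, whose differential is also written $\lambda$;
- a finite-dimensional representation $\tau$ of $H$ that is trivial on unipotent elements.

Put $\psi_\lambda=\psi\circ\lambda$ and $\sigma=\tau\otimes\psi_\lambda$. For connected $\mathbf H$, every irreducible finite-dimensional $\sigma$ has this form (Lemma 2.3). For a parabolic subgroup $P$, a double coset $HgP$ is **relevant** if $\lambda$ vanishes on $\mathfrak h\cap \operatorname{Ad}(g)\mathfrak p$. We write $\operatorname{ind}$ for compact induction.

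**Theorem B.** *For any $\mathbf H$ and $\lambda$, the following are equivalent.*

(a) *There are finitely many relevant double cosets in $H\backslash G/P_0$.*

(b) *For every $\tau$ and every compact open subgroup $K$, the module $(\operatorname{ind}_H^G\sigma)^K$ is finitely generated over the centre of the Hecke algebra $\mathcal H(G,K)$.*

(c) *For every $\tau$, every $\pi$ of finite length and every $i\ge0$, the space $\operatorname{Ext}^i_G(\operatorname{ind}_H^G\sigma,\pi)$ is finite-dimensional.*

(d) *The Iwahori-fixed vectors of $\operatorname{ind}_H^G\psi_\lambda$ form a finitely generated module over the Iwahori–Hecke algebra.*

(e) *The space $\operatorname{Hom}_G(\operatorname{ind}_H^G\psi_\lambda,\pi)$ is finite-dimensional for every unramified principal series $\pi$.*

To state the underlying criterion, fix a nondegenerate invariant symmetric form $\langle\,,\rangle$ on $\mathfrak g$. Write $g\xi$ for $\operatorname{Ad}(g)\xi$, and put
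$$A_D=\{\xi\in\mathfrak g:\langle\xi,X\rangle=\lambda(X)\text{ for all }X\in\mathfrak h\}.$$
Each $G$-orbit $O$ in the nilpotent cone $\mathcal N\subset\mathfrak g$ carries the Kirillov–Kostant symplectic form, given by
$$\omega_\xi([X,\xi],\eta)=\langle X,\eta\rangle\qquad(X\in\mathfrak g,\ \eta\in T_\xi O).\tag{1}$$
Call a subset $Z\subset\mathcal N$ **isotropic** if $a^*\omega=0$ for every orbit $O$ and every $F$-analytic map $a:Y\to O$ from a manifold with image in $Z$. For $\pi$ of finite length, let $\mathrm{WF}(\pi)$ be the closure of the union of the orbits that occur in its local character expansion.

**Theorem C.** *Let $\pi$ have finite length and let $D$ be any datum. If $\mathrm{WF}(\pi)\cap A_D$ is isotropic, then $\operatorname{Hom}_H(\pi,\sigma)$ is finite-dimensional. If this set is empty, then $\operatorname{Hom}_H(\pi,\sigma)=0$.*

Together with Lemma 2.2, this gives a twisted $p$-adic counterpart of the results of [AG] on Richardson orbits.

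**Corollary D.** *Let $P$ be a parabolic subgroup with nilradical $\mathfrak u$. Suppose $H\backslash G/P$ has finitely many relevant double cosets. Then $\dim\operatorname{Hom}_H(\pi,\sigma)<\infty$ for every $\pi$ of finite length with $\mathrm{WF}(\pi)\subset G\mathfrak u$.*

In §8 we show that Grodzicki's model has finite multiplicities, but that its conjectured uniqueness fails for $n\ge3$.

We do not treat positive characteristic or covering groups, and we do not prove a multiplicity bound that is uniform in $\pi$.

### Method

Repeated Fourier expansion reduces an arbitrary model to generalized Gelfand–Graev models of Levi subgroups (§§5–6). For such a model, a vector of high level either vanishes in the coinvariants or can be moved by $H$ to a lower level (§4).

Several ideas are borrowed. Lowering the level by contracting nilpotent elements goes back to Howe [Ho]. The compact subgroups in §4 are modelled on those of Rodier [Ro] and of [MW]. The deformation of gradings in §6 is due to Gomez, Gourevitch and Sahi [GGS].

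## 2. Preliminaries

We use the following standard facts.

**(F1) Orbits.** Let an $F$-group $\mathbf J$ act on an $F$-variety $\mathbf X$. The $F$-points of a geometric orbit form finitely many $J$-orbits, each open among those points (Borel–Serre). The union $X_{<d}$ of the orbits of dimension less than $d$ is closed. Each orbit of dimension $d$ is closed in the complement $X_{\ge d}$.

By Rosenlicht's theorem, $\mathbf X$ is a finite disjoint union of invariant locally closed subvarieties, each with an $F$-morphism $\rho$ whose geometric fibres are the orbits. We call these *Rosenlicht strata*. Also, a nonempty open set of $F$-points of a smooth irreducible variety is Zariski dense.

**(F2) Localization** [BZ, 6.9 and 6.15]. Consider a $J$-equivariant $l$-sheaf on a locally closed invariant subset $Y\subset X$. Write $V(\cdot)$ for its compactly supported sections. If $V(\Omega)_J=0$ for every orbit $\Omega\subset Y$, then $V(Y)_J=0$.

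**(F3) Bernstein's theorems** [BD; Re, VI.9–VI.10]. Let $B$ be a commutative $\mathbb C$-algebra. A smooth $B[G]$-module $\pi$ is *$B$-admissible* if every $\pi^K$ is finitely generated over $B$. Every finitely generated representation of $G$ is Noetherian and is admissible over the Bernstein centre.

For a parabolic subgroup $LU$ and any smooth $\pi$, there are arbitrarily small $K$ for which $\pi^K\to(\pi_U)^{K\cap L}$ is onto. Hence Jacquet functors preserve $B$-admissibility.

**(F4) Isotropic varieties** [CG, 1.3.30 and 3.3.7]. Over $\overline F$, a subvariety of an isotropic variety is isotropic. A nilpotent orbit meets the nilradical of a Borel subalgebra in an isotropic variety.

**Lemma 2.1.** *Let $\mathbf J\subset\mathbf G$, and let $a:Y\to O$ and $j:Y\to J$ be analytic. Suppose that $\langle a(y),\cdot\rangle|_{\mathfrak j}$ is independent of $y$ and kills $[\mathfrak j,\mathfrak j]$. Then $(ja)^*\omega=a^*\omega$.*

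*Proof.* We have $d(ja)(v)=j\,(da(v)+[X_v,a])$ with $X_v\in\mathfrak j$. Both summands lie in $\mathfrak j^\perp$. By (1), the vectors $[X_v,a]$ are $\omega$-orthogonal to $\mathfrak j^\perp\cap T_aO$. The claim follows from the $G$-invariance of $\omega$. ∎

**Lemma 2.2.** *If $H\backslash G/P$ has finitely many relevant double cosets, then $G\mathfrak u\cap A_D$ is isotropic. In particular, condition (a) of Theorem B implies that $\mathcal N\cap A_D$ is isotropic.*

*Proof.* If $A_D$ meets $g\mathfrak u=(g\mathfrak p)^\perp$, then $HgP$ is relevant. So $G\mathfrak u\cap A_D$ is a finite union of sets $H(A_D\cap g\mathfrak u)$.

Fix a geometric nilpotent orbit $\mathbf O$. By (F4), the variety $\mathbf O\cap A_D\cap g\mathfrak u$ is a finite union of smooth isotropic subvarieties $\mathbf W$. The computation in Lemma 2.1 shows that the action map $\mathbf H\times\mathbf W\to\mathbf O$ pulls $\omega$ back to zero. By generic smoothness, the closure of its image is isotropic.

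By (F4) again, our set meets $\mathbf O(F)$ inside a finite union of smooth, locally closed, isotropic $F$-subvarieties. An analytic map into such a union lands in a single one of them near each point of a dense open set. It therefore pulls $\omega$ back to zero.

The last assertion holds because $\mathcal N=G\mathfrak u_0$, where $\mathfrak u_0$ is the nilradical of $\mathfrak p_0$. ∎

**Lemma 2.3.** *If $\mathbf H$ is connected, every irreducible finite-dimensional representation $\sigma$ of $H$ comes from a datum.*

*Proof.* Take a Levi decomposition $\mathbf H=\mathbf R\ltimes\mathbf Q$. The group $Q$ is nilpotent and divisible, so the Zariski closure of $\sigma(Q)$ is connected and nilpotent. By Lie–Kolchin, $Q$ has an eigenvector. Its character is $\psi\circ\lambda$ for a unique $F$-homomorphism $\lambda:\mathbf Q\to\mathbf G_a$.

The $H$-orbit of $\lambda$ is finite, and $H$ is Zariski dense in the connected group $\mathbf H$. So $\mathbf H$ fixes $\lambda$, and we may extend $\lambda$ trivially to $\mathbf R$. By irreducibility, $\tau=\sigma\psi_\lambda^{-1}$ factors through $R$. Its kernel is open and normal in $R$. Unipotent elements of $R$ have conjugates arbitrarily close to $1$, so they lie in this kernel. ∎

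## 3. The wave front set

We need a description of $\mathrm{WF}(\pi)$ that applies to non-admissible $\pi$.

The exponential map is defined and equivariant on an invariant neighbourhood of $0$. For a lattice $\Lambda\subset\mathfrak g$, put $\Lambda^*=\{\xi:\langle\xi,\Lambda\rangle\subset\mathfrak o\}$. Fix $\xi\in\mathfrak g$. For large $n$, the Campbell–Hausdorff formula shows that $\exp(\varpi^{2n}\Lambda)$ is a group and that
$$\exp(\varpi^{2n}X)\longmapsto\psi(\langle\xi,X\rangle)$$
is a character of it. Let $\pi[\xi,\Lambda,n]$ be the corresponding eigenspace in $\pi$.

This space depends on $\xi$ only modulo $\Lambda^*$. It decreases as $\Lambda$ grows, and $g\,\pi[\xi,\Lambda,n]=\pi[g\xi,g\Lambda,n]$. If $\Lambda\subset\Lambda'$ and $n$ is large, the quotient of the two groups is $\Lambda'/\Lambda$. Therefore
$$\pi[0,\Lambda,n]=\bigoplus_{\eta\in\Lambda^*/\Lambda'^*}\pi[\eta,\Lambda',n].\tag{2}$$
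If $\Lambda=\Lambda_1\oplus\dots\oplus\Lambda_k$ and $n$ is large, the inverse function theorem gives
$$\exp(\varpi^{2n}\Lambda)=\exp(\varpi^{2n}\Lambda_1)\cdots\exp(\varpi^{2n}\Lambda_k).\tag{3}$$

For any smooth $\pi$, declare that $\xi\notin\mathrm{WF}(\pi)$ if there is a lattice $\Lambda$ such that $\pi[\xi,\Lambda,n]=0$ for all large $n$. The set $\mathrm{WF}(\pi)$ is then closed and $G$-invariant.

**Lemma 3.1.**

1. *For $\pi$ of finite length, this agrees with the definition in §1.*
2. *If $\pi$ is finitely generated, then $\mathrm{WF}(\pi)\subset\mathcal N$.*
3. *For a parabolic subgroup $LU$, we have $\mathrm{WF}(\pi_U)\subset\mathrm{WF}(\pi)\cap\mathfrak l$.*

*Proof.* (1) Take Fourier transforms with kernel $\psi(\langle\xi,X\rangle)$. Apply Harish-Chandra's expansion $\Theta_\pi\circ\exp=\sum c_O\widehat\mu_O$ [HC, Theorem 16.2] to the projector onto $\pi[\xi,\Lambda,n]$. For large $n$ this gives
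$$\dim\pi[\xi,\Lambda,n]=\sum_O c_O\,|\varpi|^{-n\dim O}\mu_O(\xi+\Lambda^*).$$
If $\xi$ is outside the closure of the orbits with $c_O\neq0$, the sum vanishes for large $\Lambda$. If $\xi$ lies in a maximal such orbit, exactly one term is nonzero for all large $\Lambda$. Since $\mathrm{WF}(\pi)$ is closed, the claim follows.

(2) Let $\pi$ be generated by $\pi^K$, where $K=\exp\Lambda_0$. If $\pi[\xi,\Lambda,n]\ne0$, the projector onto it is nonzero on some $g\pi^K$. Its character is then trivial on $\exp(\varpi^{2n}\Lambda\cap g\Lambda_0)$. Hence
$$\xi\in\Lambda^*+\varpi^{2n}g\Lambda_0^*.$$
For $\xi\in\mathrm{WF}(\pi)$, this happens for every $\Lambda$ and infinitely many $n$. So every homogeneous invariant polynomial of positive degree takes arbitrarily small values on every neighbourhood of $\xi$. Thus $\xi$ is nilpotent.

(3) Let $\xi\in\mathrm{WF}(\pi_U)$. It suffices to consider lattices $\Lambda=\Lambda_+\oplus\Lambda_0\oplus\Lambda_-$ compatible with $\mathfrak g=\mathfrak u\oplus\mathfrak l\oplus\overline{\mathfrak u}$. For infinitely many $n$, some $v\in\pi$ has nonzero image $\bar v\in\pi_U[\xi,\Lambda_0,n]$. After translating by a suitable element of the centre of $L$, we may assume that $\exp(\varpi^{2n}\Lambda_-)$ fixes $v$. By (3), the projection of $v$ to $\pi[\xi,\Lambda,n]$ still has image $\bar v$. So this projection is nonzero. ∎

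Throughout §§4–6, $\pi$ is $B$-admissible and $\mathrm{WF}(\pi)\subset\mathcal N$. Put
$$\pi_D=(\pi\otimes\sigma^\vee)_H,\qquad Z_D=\mathrm{WF}(\pi)\cap A_D.$$
The linear dual of $\pi_D$ is $\operatorname{Hom}_H(\pi,\sigma)$. The set $Z_D$ is closed and $H$-invariant. Call $D$ **good** if both of the following implications hold:

- if $Z_D$ is isotropic, then $\pi_D$ is finitely generated over $B$;
- if $Z_D$ is empty, then $\pi_D=0$.

**Theorem 3.2.** *Every datum is good.*

Theorem C is the case $B=\mathbb C$.

Goodness is invariant under $G$-conjugation. Also, $D$ is good if its restriction $D^\circ$ to the identity component of $\mathbf H$ is good, because $Z_{D^\circ}=Z_D$ and $\pi_{D^\circ}$ maps onto $\pi_D$.

## 4. Generalized Gelfand–Graev data

Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple, possibly zero. Let $\gamma$ be the cocharacter with differential $h$, and let $\mathfrak g=\bigoplus\mathfrak g_i$ be its grading, so that $f\in\mathfrak g_{-2}$. Call $D$ **standard** if:

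- $\mathbf H=\mathbf R\ltimes\mathbf Q$, where $\mathbf R$ is connected reductive and centralizes the triple;
- $\mathbf Q$ is unipotent with $\mathfrak q=\ell\oplus\mathfrak g_{\ge2}$ for some subspace $\ell\subset\mathfrak g_1$;
- $\lambda=\langle f,\cdot\rangle$ on $\mathfrak h$, so that $A_D=f+\mathfrak h^\perp$.

When $\ell$ is Lagrangian, these are Kawanaka's models. When $f=0$, they are the data with $\mathbf H$ connected reductive.

**Proposition 4.1.** *Let $D$ be standard, and suppose that $f\in\overline{H\xi}$ for every $\xi\in Z_D$. Then $\pi_D$ is finitely generated over $B$. If $Z_D=\emptyset$, then $\pi_D=0$.*

*Proof.* The element $t=\gamma(\varpi)$ normalizes $H$. For a subspace $W\subset\pi$, let $\mathrm{Im}_n(W)$ be the image of $t^{-n}W\otimes\sigma^\vee$ in $\pi_D$. Then
$$\mathrm{Im}_n(gW)=\mathrm{Im}_n(W)\qquad(g\in H).\tag{4}$$
Fix a graded lattice $\Lambda=\bigoplus\Lambda_i$ with $f\in\Lambda^*$, and put $\mathcal M_n=\mathrm{Im}_n(\pi[0,\Lambda,n])$. This is the image of $\pi^{J_n}\otimes\sigma^\vee$, where
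$$J_n=t^{-n}\exp(\varpi^{2n}\Lambda)\,t^n=\exp\bigoplus_i\varpi^{(2-i)n}\Lambda_i .$$
So $\mathcal M_n$ is finitely generated over $B$.

*Step 1. Each element of $\pi_D$ lies in $\mathcal M_n$ for all large $n$.*

By (3), $J_n=J_n^+J_n^-$, where the factors come from the degrees $i\ge2$ and $i\le1$ respectively. The factor $J_n^+$ is a subgroup of $Q$, and $\sigma$ is trivial on it because $f\in\Lambda^*$. The sets $J_n^-$ shrink to $\{1\}$.

Given $v\in\pi$, take $n$ so large that $J_n^-$ fixes $v$. Then the average $v'$ of $v$ over $J_n$ equals its average over $J_n^+$. Hence $v\otimes w$ and $v'\otimes w$ have the same image in $\pi_D$, for every $w\in\sigma^\vee$.

*Step 2. For each $\xi\in\Lambda^*$ there is a lattice $\Lambda_\xi\supset\Lambda$ such that, for all large $n$, the space $\mathrm{Im}_n(\pi[\xi,\Lambda_\xi,n])$ is contained in $\mathcal M_{n-1}$, and is zero if $\xi\notin Z_D$.*

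If $\xi\notin\mathrm{WF}(\pi)$, this holds by definition.

Suppose $\xi\notin A_D$. Since $\mathfrak h$ is graded, there is $X\in\mathfrak h\cap\mathfrak g_i$, for some $i\ge0$, with $\psi(\langle\xi,X\rangle)\ne\psi(\langle f,X\rangle)$. Choose $\Lambda_\xi$ containing $X$. The element
$$x_n=\exp(\varpi^{(2-i)n}X)\in H$$
acts on $t^{-n}\pi[\xi,\Lambda_\xi,n]$ by $\psi(\langle\xi,X\rangle)$. For large $n$ it acts on $\sigma$ by $\psi(\langle f,X\rangle)$. Indeed, $x_n$ is unipotent if $i>0$, it tends to $1$ if $i=0$, and $\langle f,X\rangle=0$ unless $i=2$. The two scalars differ, so the image is zero.

Finally, suppose $\xi\in Z_D$. Put $\Lambda^\flat=\varpi^{-2}t\Lambda$. Its dual $\varpi^2t\Lambda^*$ is open and contains $\varpi^2tf=f$. By hypothesis, there is $g\in H$ with $g\xi\in(\Lambda^\flat)^*$. Choose $\Lambda_\xi\supset g^{-1}\Lambda^\flat$. Then
$$g\,\pi[\xi,\Lambda_\xi,n]\subset\pi[g\xi,\Lambda^\flat,n]=\pi[0,\Lambda^\flat,n]=t\,\pi[0,\Lambda,n-1].$$
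Applying $\mathrm{Im}_n$ and (4) proves the claim.

*Step 3. Conclusion.*

The set $\Lambda^*$ is compact, so finitely many sets $\xi_k+\Lambda_{\xi_k}^*$ cover it. Apply (2) with $\Lambda'=\sum_k\Lambda_{\xi_k}$. For large $n$ we get
$$\pi[0,\Lambda,n]\subset\sum_k\pi[\xi_k,\Lambda_{\xi_k},n].$$
By Step 2, there is $n_0$ such that $\mathcal M_n\subset\mathcal M_{n-1}$ for all $n>n_0$. By Step 1, $\pi_D=\mathcal M_{n_0}$. If $Z_D=\emptyset$, then $\mathcal M_n=0$ for large $n$, so $\pi_D=0$. ∎

**Proposition 4.2.** *If $D$ is standard and $Z_D$ is isotropic, then $f\in\overline{H\xi}$ for every $\xi\in Z_D$. Consequently, standard data are good.*

*Proof.* The map $\operatorname{ad}f$ is injective on $\mathfrak q$. It sends $\mathfrak q$ into $\mathfrak q^\perp$, because $\lambda$ kills $[\mathfrak q,\mathfrak q]$. Choose a graded $\mathbf R$-stable complement $\mathfrak s$ to $[\mathfrak q,f]$ in $\mathfrak q^\perp$. The action map
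$$\mathbf Q\times(f+\mathfrak s)\longrightarrow f+\mathfrak q^\perp\tag{5}$$
is an $\mathbf R$-equivariant isomorphism, by the usual argument (cf. [GG, Lemma 2.1]). Namely, let $\mathbf G_m$ act on $\mathbf Q$ through conjugation by $\gamma$, and on $\mathfrak g$ by $\kappa(z)\xi=z^2\gamma(z)\xi$. Both sides of (5) are affine spaces with positive weights. The map is equivariant, and its differential at $(1,f)$ is bijective. So it is an isomorphism.

We may therefore assume that $\xi=f+y$ with $y\in\mathfrak s$. By Kempf's theorem [Ke, Corollary 4.3], there is an $F$-cocharacter $\nu$ of $\mathbf R$ such that $y_0=\lim_{z\to0}\nu(z)y$ exists and has a Zariski closed $\mathbf R$-orbit. Then $\xi_0=f+y_0$ lies in $\overline{H\xi}\subset Z_D$. We assume $y_0\ne0$ and derive a contradiction. Let $O=G\xi_0$.

Invariant polynomials separate closed orbits. So there is an $\mathbf R$-invariant polynomial $\phi$ on $\mathfrak s$, homogeneous of positive $\kappa$-weight, with $\phi(y_0)\ne0$. By (5), it extends to an $\mathbf H$-invariant polynomial on $f+\mathfrak q^\perp$. Consider the tangent vector to the $\kappa$-orbit of $\xi_0$:
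$$\eta=2\xi_0+[h,\xi_0]=2y_0+[h,y_0].$$
It lies in $\mathfrak h^\perp$, since that space is graded and contains $y_0$. It lies in $T_{\xi_0}O$ by the Jacobson–Morozov theorem. Moreover $d\phi(\eta)\ne0$, so
$$\eta\notin[\mathfrak h,\xi_0].\tag{6}$$

By (5), the stabilizer $\mathbf C$ of $\xi_0$ in $\mathbf H$ is the stabilizer of $y_0$ in $\mathbf R$. It is reductive by Matsushima's theorem. Hence the set $O^{\mathbf C}$ of $\mathbf C$-fixed points is a symplectic manifold, with tangent spaces $(T_\zeta O)^{\mathbf C}$.

Put $\mathfrak k=\mathfrak h^{\mathbf C}$, and let $\mu:O^{\mathbf C}\to\mathfrak k^*$ be restriction of functionals. A $\mathbf C$-invariant functional on $\mathfrak h$ is determined by its restriction to $\mathfrak k$. So the fibre of $\mu$ through $\xi_0$ is
$$Y=O^{\mathbf C}\cap A_D\subset Z_D.$$

By (1), $\ker d\mu_\zeta$ is the symplectic orthogonal of $[\mathfrak k,\zeta]$ in $T_\zeta O^{\mathbf C}$. The rank of $d\mu_\zeta$ is therefore $\dim\mathfrak k-\dim\mathfrak k_\zeta$, where $\mathfrak k_\zeta$ is the centralizer of $\zeta$. Now $\mathfrak k_\zeta\supset\mathfrak k\cap\mathfrak c=\mathfrak k_{\xi_0}$. So the rank is maximal at $\xi_0$, and hence constant nearby.

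Thus $Y$ is a manifold near $\xi_0$, with tangent space $\ker d\mu_{\xi_0}$. This space is isotropic by hypothesis, so it is contained in its symplectic orthogonal $[\mathfrak k,\xi_0]$. But $\eta$ is fixed by $\mathbf C$ and lies in $\mathfrak h^\perp$, so $\eta\in\ker d\mu_{\xi_0}$. This contradicts (6). ∎

## 5. Fourier expansion

A *grading element* is a rational multiple $S\in\mathfrak g$ of the differential of an $F$-cocharacter. It defines a grading $\mathfrak g=\bigoplus_{i\in\mathbb Q}\mathfrak g_i^S$ and a parabolic subgroup $\mathbf P_S=\mathbf L_S\mathbf U_S$ with Lie algebra $\mathfrak g^S_{\ge0}$. Rational combinations of commuting grading elements are grading elements.

Suppose $\mathbf H\subset\mathbf P_S$. We call $D$:

- **$S$-prepared** if $\mathfrak g^S_{>2}\subset\mathfrak h$ and $\lambda$ vanishes on $\mathfrak g^S_{>2}$;
- **$(S,f)$-adapted**, for $f\in\mathfrak g^S_{-2}$, if $\mathfrak g^S_{\ge2}\subset\mathfrak h$ and $\lambda=\langle f,\cdot\rangle$ on $\mathfrak g^S_{\ge2}$.

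In this section $D$ is $S$-prepared, and we drop the superscript $S$. Put $\mathfrak n=\mathfrak g_{\ge2}$ and $\mathbf N=\exp\mathfrak n$. The group $\mathbf H$ acts on $\mathfrak g_{-2}$ through $\mathbf L_S$; write $Y\cdot\varphi$ for the derived action of $Y\in\mathfrak h$. This action preserves the affine space
$$E=\{\varphi\in\mathfrak g_{-2}:\langle\varphi,\cdot\rangle=\lambda\text{ on }\mathfrak h\cap\mathfrak n\}.$$

For $\varphi\in E$, let $\mathbf H_\varphi$ be its stabilizer. There is a ratio of modulus characters $\delta_\varphi$ such that $(\operatorname{ind}_{H_\varphi}^HW)_H=(W\otimes\delta_\varphi)_{H_\varphi}$ for all $W$. It is trivial on unipotent elements. Define a datum $D_\varphi=(\mathbf H_\varphi\mathbf N,\lambda_\varphi,\tau_\varphi)$ by
$$\lambda_\varphi(x\exp X)=\lambda(x)+\langle\varphi,X\rangle,\qquad\tau_\varphi(x\exp X)=\tau(x)\delta_\varphi(x)^{-1}.$$
These formulas are well defined because $\varphi\in E$. The $F$-points of $\mathbf H_\varphi\mathbf N$ are $H_\varphi N$, since $\mathbf H\cap\mathbf N$ is unipotent. The datum $D_\varphi$ is $(S,\varphi)$-adapted.

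We have $A_D\subset\mathfrak g_{\ge-2}$. The projection $\mathrm{pr}$ to $\mathfrak g_{-2}$ maps $A_D$ equivariantly into $E$.

**Lemma 5.1.** *Suppose $Z_D$ is isotropic.*

1. *Each $Z_{D_\varphi}$ is isotropic, and is empty unless $\varphi\in\mathrm{pr}(Z_D)$.*
2. *The set $\mathrm{pr}(Z_D)$ is a finite union of $H$-orbits.*

*Proof.* For $\xi\in\mathfrak g_{\ge-2}$, $X\in\mathfrak g_2$ and $Y\in\mathfrak h$, comparing degrees gives
$$\langle\exp(X)\xi,Y\rangle=\langle\xi,Y\rangle-\langle X,\,Y\cdot\mathrm{pr}\,\xi\rangle.\tag{7}$$

(1) Let $\xi\in A_{D_\varphi}$. Then $\xi\in\mathfrak g_{\ge-2}$ and $\mathrm{pr}\,\xi=\varphi$. The functional $Y\mapsto\langle\xi,Y\rangle-\lambda(Y)$ on $\mathfrak h$ kills $\mathfrak h_\varphi$. So it equals $\langle X(\xi),Y\cdot\varphi\rangle$ for some $X(\xi)\in\mathfrak g_2$, which we may choose affine-linear in $\xi$.

By (7), the map $\xi\mapsto\exp(X(\xi))\xi$ sends $Z_{D_\varphi}$ into $Z_D\cap\mathrm{pr}^{-1}(\varphi)$. By Lemma 2.1 with $\mathbf J=\mathbf N$, composing with this map does not change pullbacks of $\omega$. This proves (1).

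(2) There are finitely many nilpotent $G$-orbits. Fix one, $O\subset\mathrm{WF}(\pi)$, with geometric orbit $\mathbf O$. Partition the variety $\mathbf O\cap A_D$ into finitely many smooth irreducible $F$-subvarieties $\mathbf W$ with two properties: $\mathrm{pr}(\mathbf W)$ lies in one Rosenlicht stratum of $E$, and $\dim\mathfrak h\cdot\mathrm{pr}\,\xi$ is constant on $\mathbf W$. The set $W=\mathbf W(F)\cap O$ is open in $\mathbf W(F)$. Assume it is nonempty, so that it is Zariski dense.

Let $\xi_0\in W$, and let $X_0\in\mathfrak g_2$ be orthogonal to $\mathfrak h\cdot\mathrm{pr}\,\xi_0$. By constancy of dimension, $X_0$ extends near $\xi_0$ to an analytic function $X(\xi)\in\mathfrak g_2$ orthogonal to $\mathfrak h\cdot\mathrm{pr}\,\xi$. By (7), the map
$$(s,\xi)\longmapsto\exp(sX(\xi))\,\xi\qquad(s\in F)$$
takes values in $Z_D$. Isotropy at $(0,\xi_0)$ gives
$$0=\omega([X_0,\xi_0],\eta)=\langle X_0,\mathrm{pr}\,\eta\rangle\qquad(\eta\in T_{\xi_0}W).$$

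Thus $\mathrm{pr}(T_{\xi_0}W)\subset\mathfrak h\cdot\mathrm{pr}\,\xi_0$. The morphism $\rho\circ\mathrm{pr}$ therefore has zero differential on a Zariski dense subset of $\mathbf W$, so it is constant. Hence $\mathrm{pr}(W)$ lies in one geometric orbit, and (F1) finishes the proof. ∎

**Proposition 5.2.** *If $D$ is $S$-prepared and every $D_\varphi$ is good, then $D$ is good.*

*Proof.* Assume $Z_D$ is isotropic. By Lemma 5.1, every $\pi_{D_\varphi}$ is finitely generated, and it vanishes outside the finitely many orbits in $\mathrm{pr}(Z_D)$. Call those orbits exceptional.

Put $V=\pi_{H\cap N,\psi_\lambda}\otimes\sigma^\vee$, so that $\pi_D=V_H$. The group $N$ acts on the first factor through the vector group $\mathfrak g_2$. By Fourier transform, $V$ is the space of compactly supported sections of an $H$-equivariant $l$-sheaf on $E$. Its stalk at $\varphi$ is $\pi_{N,\psi\circ\lambda_\varphi}\otimes\sigma^\vee$. By the choice of $\delta_\varphi$,
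$$V(H\varphi)_H=\pi_{D_\varphi}.$$

Filter $E$ by orbit dimension. In each stratum, separate off the exceptional orbits, which are closed there by (F1). This gives a finite filtration of $V$ by $B[H]$-submodules. Each graded piece is either $V(\Omega)$ for an exceptional orbit $\Omega$, or $V(E')$ for a locally closed invariant set $E'$ containing no exceptional orbit. In the first case the coinvariants are finitely generated. In the second they vanish by (F2).

Coinvariants are right exact, so $\pi_D$ is finitely generated. If $Z_D=\emptyset$, there are no exceptional orbits, and $\pi_D=0$. ∎

## 6. Proof of Theorem 3.2

We argue by induction on $\dim\mathbf G$. Every datum is $(0,0)$-adapted. It therefore suffices to prove the following statement, which we do by descending induction on $\dim Gf$:

> For every grading element $S$ with $f\in\mathfrak g^S_{-2}$, every $(S,f)$-adapted datum is good.

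Fix $f$. Assume the theorem for proper Levi subgroups, and the statement for nilpotent orbits of larger dimension. Whenever we consider an adapted datum, we may assume that $\mathbf H$ is connected.

If $D$ is $(S,f)$-adapted, then $\lambda([\mathfrak h,\mathfrak g_2^S])=0$. Writing $\mathfrak g^f$ for the centralizer of $f$, we deduce that
$$\mathfrak h\subset(\mathfrak g^f\cap\mathfrak g_0^S)\oplus\mathfrak g^S_{>0}.\tag{8}$$

**Claim.** *Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple, and let $T$ be a noncentral grading element commuting with it. Put $S_s=h+sT$. For every rational $s>0$, every $(S_s,f)$-adapted datum is good.*

*Proof of the claim.* Let $\mathfrak g_{i,j}$ be the joint eigenspaces of $(h,T)$. Call $s>0$ *critical* if $i+sj\in\{0,2\}$ for some weight $(i,j)$ with $j\ne0$. There are finitely many critical values. Let $D$ be $(S_s,f)$-adapted. The weights of $h$ on $\mathfrak g^f$ are nonpositive, so (8) gives
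$$\mathfrak h\subset\bigoplus_{i+sj>0}\mathfrak g_{i,j}\ \oplus\bigoplus_{i+sj=0,\ j\ge0}\mathfrak g_{i,j}.\tag{9}$$

First suppose that $s$ exceeds all critical values. Then $\mathbf U_T\subset\mathbf H\subset\mathbf P_T$, and $\lambda$ vanishes on $\mathbf U_T$. Hence
$$\pi_D=(\pi_{U_T})_{D'},$$
where $D'$ is the restriction of $D$ to $\mathbf H\cap\mathbf L_T$. The Jacquet module is $B$-admissible by (F3). By Lemma 3.1(3), its wave front set is nilpotent and $Z_{D'}\subset Z_D$. The form $\omega$ on a $G$-orbit restricts to the corresponding form on an $L_T$-orbit. So $D$ is good by induction on $\dim\mathbf G$.

It now suffices to deduce the claim for $s$ from the claim for $s'>s$, when the open interval $(s,s')$ contains no critical value. Write $S'=S_{s'}$ and $\mathbf L=\mathbf L_{S'}$.

By (9), $\mathfrak h\subset\mathfrak g^{S'}_{\ge0}$. Also $\mathfrak g^{S'}_{>2}\subset\mathfrak g^{S_s}_{\ge2}\subset\mathfrak h$, and $\lambda=\langle f,\cdot\rangle$ vanishes on $\mathfrak g^{S'}_{>2}$. Thus $D$ is $S'$-prepared. By Proposition 5.2, it is enough to show that each $D_\varphi$ is good.

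The spaces $\mathfrak g_{i,j}$ with $i+s'j=2$ and $j\le0$ lie in $\mathfrak g^{S_s}_{\ge2}$. Hence $\varphi-f$ is orthogonal to them, and so it has only negative $T$-weights. It follows that $f\in\overline{L\varphi}$.

If $\dim G\varphi>\dim Gf$, then $D_\varphi$ is good by the descending induction.

Otherwise, $\varphi$ lies in the geometric orbit $\mathbf O$ of $f$. The Zariski tangent space of $\mathbf O\cap\mathfrak g^{S'}_{-2}$ at $f$ is contained in
$$[\mathfrak g,f]\cap\mathfrak g^{S'}_{-2}=[\mathfrak l,f].$$
So this variety is smooth at $f$, and $Lf$ is a neighbourhood of $f$ in its $F$-points. Since $f\in\overline{L\varphi}$, we conclude that $\varphi\in Lf$. Thus $D_\varphi$ is conjugate to an $(S',f)$-adapted datum, which is good by the claim for $s'$. This proves the claim. ∎

Now let $D$ be any $(S,f)$-adapted datum. The graded Jacobson–Morozov theorem gives a triple $(e,h,f)$ with $h\in\mathfrak g_0^S$ and $e\in\mathfrak g_2^S$. Then $T=S-h$ commutes with the triple. If $T$ is noncentral, the claim with $s=1$ shows that $D$ is good.

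If $T$ is central, we may replace $S$ by $h$. Let $\mathbf M$ be the identity component of the centralizer of the triple; it is reductive. By (8), $\mathbf H\subset\mathbf M\mathbf U_h$. Let $\overline{\mathbf H}$ be the image of $\mathbf H$ in $\mathbf M$.

*Case 1: $\overline{\mathbf H}$ is not reductive.* By the Borel–Tits theorem, it lies in a proper $F$-parabolic subgroup of $\mathbf M$. Write this subgroup as $\mathbf M\cap\mathbf P_{T'}$, where $T'$ is a noncentral grading element of $\mathbf M$. For small rational $s>0$,
$$\mathfrak h\subset\mathfrak g_{\ge0}^{h+sT'},\qquad\mathfrak g_{\ge2}^{h+sT'}\subset\mathfrak g^h_{\ge2}.$$
So $D$ is $(h+sT',f)$-adapted, and it is good by the claim.

*Case 2: $\overline{\mathbf H}$ is reductive.* Then $\mathbf Q=\mathbf H\cap\mathbf U_h$ is the unipotent radical of $\mathbf H$. By Mostow's theorem, after conjugating by an element of $U_h$ we have $\mathbf H=\mathbf R\ltimes\mathbf Q$ with $\mathbf R\subset\mathbf M$. This conjugation preserves adaptedness. We have $\mathfrak q=\ell\oplus\mathfrak g^h_{\ge2}$ with $\ell\subset\mathfrak g^h_1$, and $\lambda$ vanishes on the reductive group $\mathbf R$.

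The functional $\lambda|_\ell$ is $\mathbf R$-invariant, and $\operatorname{ad}f:\mathfrak g^h_1\to\mathfrak g^h_{-1}$ is bijective. So $\lambda|_\ell=\langle[X,f],\cdot\rangle$ for some $\mathbf R$-fixed $X\in\mathfrak g_1^h$. The element $u=\exp X$ normalizes $\mathbf Q$ and centralizes $\mathbf R$, and $\lambda=\langle uf,\cdot\rangle$ on $\mathfrak q$. Conjugating by $u^{-1}$ makes $D$ standard. It is good by Proposition 4.2.

This proves Theorem 3.2, and with it Theorem C and Corollary D. ∎

## 7. Proofs of Theorems A and B

**(a) ⇒ (b).** Take $\pi=C_c^\infty(G/K)$, and let $B$ be the centre of $\operatorname{End}_G(\pi)\cong\mathcal H(G,K)$. The representation $\pi$ is finitely generated. So it is $B$-admissible by (F3), and $\mathrm{WF}(\pi)\subset\mathcal N$ by Lemma 3.1.

For a suitable modulus character $\delta$ of $H$, integration over $H$ gives an isomorphism of Hecke modules
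$$(\pi\otimes\sigma\delta)_H\cong(\operatorname{ind}_H^G\sigma)^K.$$
The left side is $\pi_{D'}$ for $D'=(\mathbf H,-\lambda,(\tau\delta)^\vee)$. The homomorphisms $\lambda$ and $-\lambda$ have the same relevant double cosets. Now apply Lemma 2.2 and Theorem 3.2.

**(b) ⇒ (c).** Only finitely many Bernstein components of $\operatorname{ind}_H^G\sigma$ contribute. Each is generated by its $K$-fixed vectors for some $K$, so each is finitely generated by (b). By Noetherianity, each has a resolution by finitely generated projective representations. The space of maps from such a representation to an admissible one is finite-dimensional.

**(b) ⇒ (d)** and **(c) ⇒ (e)** are immediate.

**(d) ⇒ (e).** By Frobenius reciprocity and Jacquet's lemma, every nonzero subrepresentation of an unramified principal series has a nonzero Iwahori-fixed vector. So a map into it is determined by its restriction to Iwahori-fixed vectors. That restriction is determined by the images of finitely many generators in a finite-dimensional space.

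**(e) ⇒ (a).** Write $P_0=M_0U_0$. Let $P^1$ be the product of $U_0$ and the maximal compact subgroup of $M_0$. It is an increasing union of compact groups, so taking $P^1$-coinvariants is exact. The ring $\mathcal R=\mathbb C[P_0/P^1]$ is Noetherian.

Regard $\operatorname{ind}_H^G\psi_\lambda$ as the compactly supported sections of a sheaf on $H\backslash G$. For a locally closed union $Y$ of $(H,P_0)$-double cosets, let $\mathcal M(Y)$ be the $P^1$-coinvariants of the compactly supported sections over $H\backslash Y$. By Frobenius reciprocity, (e) says that $\operatorname{Hom}_{\mathcal R}(\mathcal M(G),\chi)$ is finite-dimensional for every character $\chi$ of $P_0/P^1$.

We need two observations.

- *If $Y$ contains no relevant double coset, then $\mathcal M(Y)=0$.* For $g\in Y$, the homomorphism $\lambda$ is nonzero on the unipotent radical of $\mathbf H\cap g\mathbf P_0g^{-1}$. All unipotent elements of $P_0$ lie in $U_0$, so $\psi_\lambda$ is nontrivial on $H\cap gU_0g^{-1}$. Now apply (F2) to $U_0$.

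- *If $\Omega=HgP_0$ is relevant, then $\mathcal M(\Omega)$ is cyclic and maps onto some character $\chi:P_0/P^1\to p^{\mathbb Q}$.* Indeed, $\mathcal M(\Omega)=C_c^\infty(H'\backslash P_0)_{P^1}$, where $H'=P_0\cap g^{-1}Hg$. Each $P^1$-orbit contributes one dimension, and $P_0$ permutes these orbits transitively. The ratio of the modulus characters of $H'$ and $P_0$ takes values in $p^{\mathbb Z}$ and is trivial on $H'\cap P^1$. It therefore extends to a character $P_0/P^1\to p^{\mathbb Q}$, which gives a relatively invariant measure on $H'\backslash P_0$.

Suppose (a) fails. Let $d$ be the least dimension in which there are infinitely many relevant double cosets. By the two observations and (F1), $\mathcal M(G_{<d})$ is finitely generated. The exact sequence
$$\operatorname{Hom}_{\mathcal R}(\mathcal M(G),\chi)\to\operatorname{Hom}_{\mathcal R}(\mathcal M(G_{\ge d}),\chi)\to\operatorname{Ext}^1_{\mathcal R}(\mathcal M(G_{<d}),\chi)$$
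shows that its middle term is finite-dimensional for every $\chi$.

Next, there are uncountably many relevant double cosets of dimension $d$. Their union is the set of $F$-points of a constructible subset of $\mathbf G$. Cut this subset into smooth irreducible pieces, each inside a Rosenlicht stratum for $\mathbf H\times\mathbf P_0$. By (F1), $\rho$ is nonconstant on some piece that has an $F$-point. It then has nonzero differential at an $F$-point of that piece, so it takes uncountably many values.

There are only countably many characters $P_0/P^1\to p^{\mathbb Q}$. Hence infinitely many of these double cosets $\Omega$ share the same $\chi$. Each is closed in $G_{\ge d}$, so $\mathcal M(G_{\ge d})$ maps onto any finite direct sum of the modules $\mathcal M(\Omega)$. The middle term above is therefore infinite-dimensional for this $\chi$. This contradiction proves Theorem B. ∎

**Proof of Theorem A.** Suppose $H\backslash G/P_0$ is finite. This remains true for the identity component of $\mathbf H$. We may therefore assume that $\mathbf H$ is connected, and then that $\sigma$ is irreducible. By Lemma 2.3, $\sigma$ comes from a datum. Lemma 2.2 and Theorem C give the finiteness.

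Conversely, assume that all the multiplicities are finite. They are then finite for all representations of finite length. By Frobenius reciprocity, $\operatorname{Hom}_G(\operatorname{ind}_H^G1,\pi)=\operatorname{Hom}_H(\pi^\vee,\delta)$ for admissible $\pi$ and a modulus character $\delta$. So (e) holds with $\lambda=0$. Every double coset is relevant for $\lambda=0$, and Theorem B shows that $H\backslash G/P_0$ is finite. ∎

## 8. The Bessel model of $\mathrm{GSp}_{2n}$

Let $\mathbf G=\mathrm{GSp}_{2n}$, with Siegel parabolic $\mathbf L\mathbf U$. A nondegenerate quadratic form $b$ on $F^n$ defines a homomorphism $\lambda:\mathbf U\to\mathbf G_a$, whose stabilizer in $\mathbf L$ is $\mathrm{GO}(b)$. Let $\mathbf R$ be this group or its identity component. Put $\mathbf H=\mathbf R\ltimes\mathbf U$, and extend $\lambda$ trivially to $\mathbf R$. This is the model whose uniqueness is conjectured in [Gr, §1].

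**Proposition 8.1.** *This model satisfies the conditions of Theorem B. If $n\ge3$, then $\dim\operatorname{Hom}_H(\pi,\psi_\lambda)\ge2$ for every unramified principal series $\pi$ with trivial central character.*

*Proof.* An orthogonal basis $v_1,\dots,v_n$ defines a flag in $F^n$. This gives Borel subgroups $B_L\subset L$ and $B_L\overline U\subset G$. The stabilizer of the latter in $H$ is generated by the centre $Z(G)$ and a finite group of sign changes. Its $H$-orbit therefore has dimension $n^2$, so it is open and relevant. Thus $\mathbf H$ is spherical, and Theorem B applies.

The square class of $b(v_1)b(v_2)$ is an invariant of the $H$-orbit. A nondegenerate form of dimension at least two represents at least half of the square classes of $F$, and there are at least four such classes. Applying this to $v_1^\perp$, we find at least two open relevant orbits when $n\ge3$.

Form the module $\mathcal M(G)$ of §7 for $-\lambda$. It is finitely generated over the domain $\mathbb C[P_0/P^1Z(G)]$, since there are finitely many double cosets. The two open orbits give a free submodule of rank two. So every fibre of $\mathcal M(G)$ has dimension at least two. Since $H$ is unimodular, Frobenius reciprocity gives the stated bound. ∎

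## References

- **[AAG]** A. Aizenbud, N. Avni, D. Gourevitch, *Spherical pairs over close local fields*, Comment. Math. Helv. 87 (2012); arXiv:0910.3199.
- **[AG]** A. Aizenbud, D. Gourevitch, *Finite multiplicities beyond spherical spaces*, arXiv:2109.00204.
- **[BBF]** B. Brubaker, D. Bump, S. Friedberg, *Matrix coefficients and Iwahori–Hecke algebra modules*, arXiv:1507.07572.
- **[BD]** J. Bernstein, *Le « centre » de Bernstein* (written by P. Deligne), in *Représentations des groupes réductifs sur un corps local*, Hermann, 1984.
- **[BZ]** J. Bernstein, A. Zelevinsky, *Representations of the group GL(n,F) where F is a non-Archimedean local field*, Russian Math. Surveys 31 (1976).
- **[CG]** N. Chriss, V. Ginzburg, *Representation Theory and Complex Geometry*, Birkhäuser, 1997.
- **[De]** P. Delorme, *Constant term of smooth $H_\psi$-spherical functions on a reductive p-adic group*, Trans. Amer. Math. Soc. 362 (2010).
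- **[Den]** T. Deng, *Generalized Whittaker models and rational orbit closures for reductive groups*, arXiv:2611.37361.
- **[GG]** W. L. Gan, V. Ginzburg, *Quantization of Slodowy slices*, Int. Math. Res. Not. 2002.
- **[GGS]** R. Gomez, D. Gourevitch, S. Sahi, *Generalized and degenerate Whittaker models*, Compos. Math. 153 (2017); arXiv:1502.06483.
- **[Gr]** W. Grodzicki, *The non-split Bessel model on GSp(2n) as an Iwahori–Hecke algebra module*, arXiv:1701.01174.
- **[HC]** Harish-Chandra, *Admissible Invariant Distributions on Reductive p-adic Groups*, Amer. Math. Soc., 1999.
- **[Ho]** R. Howe, *The Fourier transform and germs of characters (case of $\mathrm{GL}_n$ over a p-adic field)*, Math. Ann. 208 (1974).
- **[Ke]** G. Kempf, *Instability in invariant theory*, Ann. of Math. 108 (1978).
- **[KO]** T. Kobayashi, T. Oshima, *Finite multiplicity theorems for induction and restriction*, Adv. Math. 248 (2013).
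- **[MW]** C. Mœglin, J.-L. Waldspurger, *Modèles de Whittaker dégénérés pour des groupes p-adiques*, Math. Z. 196 (1987).
- **[Re]** D. Renard, *Représentations des groupes réductifs p-adiques*, Soc. Math. France, 2010.
- **[Ro]** F. Rodier, *Modèle de Whittaker et caractères de représentations*, Lecture Notes in Math. 466, 1975.
- **[SV]** Y. Sakellaridis, A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).
- **[Va]** S. Varma, *On a result of Moeglin and Waldspurger in residual characteristic 2*, Math. Z. 277 (2014).
- **[YD]** A. Yom Din, *A Paley–Wiener theorem for spherical p-adic spaces and Bernstein morphisms*, arXiv:2002.10063.
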